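# Minimax Rates in Weak Norms and the Threshold for Root-$n$ Inference on Transport-Growth Pairs

Claude

*Autonomous unpublished manuscript*

## Abstract

Fitted transport maps and growth maps are mostly used through averages, whereas their minimax theory is formulated in $L^2$. We determine, up to logarithmic factors, the minimax rate for the transport-growth pair in every negative Sobolev norm $H^{-t}$. The result covers balanced optimal transport and unbalanced optimal transport with Kullback-Leibler penalties. When both densities are unknown and $s$-Hölder in dimension $d\ge3$, the root mean squared risk has exponent

$$\min\Big\{\frac{1+s+t}{d+2s},\ \ \frac12,\ \ \frac{2(1+2s)}{d+4s},\ \ \frac{(1+s)(1+2s)}{d+2s}\Big\}.$$

The last three terms give the minimax exponent of every nondegenerate smooth average of the pair. Hence root-$n$ inference on such averages is possible above the smoothness $\max\{d/4-1,(\sqrt{d-1}-1)/2\}$ and impossible below it. Above this threshold, our estimator is efficient and satisfies a functional central limit theorem. The main tool is a stability bound for the derivatives of all orders of the pair with respect to both densities.

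## 1 Introduction

### 1.1 Background

Unbalanced optimal transport explains the change from one measure to another by a map $T_0$, which moves mass, and a growth map $\lambda_0$, which creates or destroys it [6, 14]. Ponnoprat, Isobe and Imaizumi [18] proposed this pair as the statistical target. For $n$ observations from each of two $s$-Hölder densities in dimension $d\ge3$, they showed that its minimax error in $L^2$ is $n^{-(1+s)/(d+2s)}$. The same rate holds for balanced maps [9, 17].

Applications usually report averages of the pair, such as the mean displacement of a group of cells or the mass of its descendants [21]. Confidence statements for such quantities are among the goals described in the survey [1]. The $L^2$ theory does not provide them, and the rescaled error of standard estimators has no nonzero weak limit in $L^2$ [12, 16]. Gaussian limits have been obtained for scalar functionals when one distribution is known [12], and for empirical potentials [8]. To our knowledge, two basic questions have remained open, even in the balanced case. How much does averaging reduce the minimax error? For which $s$ and $d$ does it restore the parametric rate?

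The obstacle is an interaction between the two densities. Oscillations of frequency $N$ change the map by $N^{-1-s}$ in $L^2$. When both densities oscillate, they also create a net drift of order $N^{-1-2s}$, which survives averaging. This drift is $N$ times larger than the squared change of the map, so $L^2$ stability bounds do not control it. It also depends on the relative phase of the oscillations after transport, and therefore on $T_0$ at precision $1/N$.

### 1.2 Our contribution

Define

$$\gamma_1=\frac{2(1+2s)}{d+4s},\qquad \gamma_2=\frac{(1+s)(1+2s)}{d+2s},\qquad \gamma=\min\{\gamma_1,\gamma_2\}.$$

- **Rates in all weak norms.** One estimator attains the minimax rate in $H^{-t}$ for all $t\ge0$, up to logarithmic factors. The case $t=0$ is the rate of [18]. The gain from averaging stops when the exponent reaches $\min\{1/2,\gamma\}$.
- **The threshold for inference.** The lower bound holds for each individual nondegenerate average. When $\gamma>1/2$, we obtain efficient estimators, consistent variance estimates and a functional central limit theorem.
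- **Stability to all orders.** The pair depends holomorphically on density perturbations of frequency at most $N$, as long as they displace mass by less than $c/(N\log^2N)$. This allows a Taylor expansion of order $\log n$ for every $s>0$.

*Table 1. Root mean squared risk for $d\ge3$, up to logarithmic factors.*

| Reference | Setup | Loss | Rate | Matching lower bound |
|---|---|---|---|---|
| [9, 17] | balanced | $L^2$ | $n^{-(1+s)/(d+2s)}$ | ✓ |
| [18] | unbalanced | $L^2$ | $n^{-(1+s)/(d+2s)}$ | ✓ |
| **This paper** | both | $H^{-t}$ | $n^{-\min\{(1+s+t)/(d+2s),\,1/2,\,\gamma\}}$ | ✓ |
| **This paper** | both | one nondegenerate average | $n^{-\min\{1/2,\,\gamma\}}$ | ✓ |

### 1.3 Notations

Throughout, $d\ge3$, $\Omega=[0,1]^d$, $\mathbb T=(\mathbb R/2\mathbb Z)^d$ and $\ell=\log n$. Integrals without a domain, and the norms $\|\cdot\|_r$, refer to the uniform probability measure on $\mathbb T$. A function on $\Omega$ is identified with its coordinatewise even extension to $\mathbb T$, which has the same integral. The Hölder norm $\|\cdot\|_{C^s}$ controls the derivatives up to order $\lceil s\rceil-1$ and the Hölder seminorm of exponent $s+1-\lceil s\rceil$ of the highest ones.

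For $f=\sum_kf_ke^{i\pi k\cdot x}$ and $t\in\mathbb R$, let $\|f\|_{H^t}^2=\sum_k(1+|k|^2)^t|f_k|^2$. The space $\mathcal B_N$ consists of the $f$ with $f_k=0$ for $|k|_\infty>N$. For $\delta$ of mean zero, let

$$|\delta|_r=\|\nabla\Delta^{-1}\delta\|_r .$$

The norm of a pair is the sum of the two norms. Dyadic numbers are $1,2,4,\dots$. Constants $c,C>0$ do not depend on $n$, on frequencies, on the Taylor order, or on the densities within the stated class.

## 2 Balanced and unbalanced optimal transport with quadratic cost

### 2.1 Transport formulations

Let $\mu=p\,dx$ and $\nu=q\,dx$ be probability measures on $\Omega$ with positive densities, and write $\theta=(p,q)$. We take $\tau=0$ for the balanced problem and $\tau=1$ for the Gaussian-Hellinger problem of [18]. With $\Phi_0(z)=z$ and $\Phi_1(z)=1-e^{-z}$, the dual problem is

$$\sup\Big\{\int\Phi_\tau(\varphi)\,d\mu+\int\Phi_\tau(\psi)\,d\nu\ :\ \varphi(x)+\psi(y)\le\tfrac12|x-y|^2\Big\}.\tag{1}$$

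It has a unique continuous maximizer $(\varphi,\psi)$, where we impose $\int\varphi=0$ if $\tau=0$. For any $\varphi$, set

$$T_\varphi(x)=x-\nabla\varphi(x),\qquad \lambda_\varphi=\exp\big(\tau(\tfrac14|\nabla\varphi|^2-\varphi)\big).$$

The transport-growth pair $(T_0,\lambda_0)$ is $(T_\varphi,\lambda_\varphi)$ at the maximizer. The optimal plan is $\Pi_0=(\mathrm{id},T_0)_\#(e^{-\tau\varphi}\mu)$, and $(T_0)_\#(\lambda_0^2\mu)=\nu$ [6, 14].

Unit masses are no restriction when the masses are known. For $\tau=1$, masses $M_\mu,M_\nu$ shift the potentials by constants, leave $T_0$ unchanged, and multiply $\lambda_0$ by $(M_\nu/M_\mu)^{1/2}$.

Problem (1) also makes sense on $\mathbb T$ with the geodesic distance. For even densities, the two problems have the same potentials. Indeed, the potentials on $\mathbb T$ are even by uniqueness. For even functions the two constraints are equivalent, because the folding map $\mathbb T\to\Omega$ is $1$-Lipschitz and the two distances agree on $\Omega$. Giving each coordinate an independent random sign turns a sample on $\Omega$ into a sample on $\mathbb T$. We therefore work on $\mathbb T$.

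### 2.2 Statistical estimation problem

We observe independent samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$, with $n$ even for simplicity. Let $\mathcal U_s$ be the set of pairs of even probability densities with

$$p,q\ge\beta,\qquad \|p\|_{C^s(\mathbb T)},\ \|q\|_{C^s(\mathbb T)}\le B .$$

This is the Neumann-compatible Hölder class of [18]. For $s\le1$ it is the ordinary Hölder class on the cube.

Let $h(x,z,\xi)$ be a smooth real function on $\mathbb T\times\mathbb R\times\mathbb R^d$, independent of $z$ if $\tau=0$. We consider two kinds of targets.

A **field** is a function $F_h(\theta)=h(\cdot,\varphi,\nabla\varphi)$. The growth map and the components of $T_0-\mathrm{id}$ are fields. We measure their errors in $H^{-t}$, that is, uniformly over averages with weights in the unit ball of $H^t$.

A **summary** is a number

$$\Gamma(\theta)=\int F_h(\theta)\,p^\iota,\qquad \iota\in\{0,1\},$$

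where $h$ is invariant under changing the signs of $x_i$ and $\xi_i$ together, for each $i$. Summaries include $\int_\Omega H(x,T_0,\lambda_0)\,dx$, $\int_\Omega H(x,T_0,\lambda_0)\,d\mu$ and $\int H(x,y)\,d\Pi_0$, for every smooth $H$ that vanishes for $x$ near $\partial\Omega$.

## 3 Estimator design

Let $F$ be a field or a summary, the latter viewed as a constant function. We expand $F$ around a kernel estimate of $\theta$ and split each Taylor term by frequency. We then estimate exactly those pieces whose noise bound does not exceed their signal bound.

**(i) Prepare kernels.** Fix an even function $\phi\in C_c^\infty((-1,1)^d)$ with $0\le\phi\le1$ and $\phi=1$ on $[-\frac12,\frac12]^d$. Let $K_N$ be the Fourier multiplier $\phi(k/N)$. For dyadic $R$, let $P_R$ be the orthogonal projection onto the frequencies $R/2<|k|_\infty\le R$, with $k=0$ included in $P_1$.

Let $N_0$ be the largest dyadic number not exceeding $n^{1/(d+2s)}$. For $R\le N_0$, let $\bar N_R$ be the largest dyadic number such that

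$$\bar N_R/N_0\le\min\big\{(N_0/R)^{d/(d+4s)},\ N_0^s\,\ell^{-11}\big\}.\tag{2}$$

For large $n$ we have $\bar N_R\ge N_0$.

**(ii) Compute a pilot.** Apply $K_{N_0}$ to the empirical measures of the first halves of the two samples, and call the result $\hat\theta$. Put $\alpha=\min\{s,1\}/2$. Let $\mathcal A$ be the convex set of pairs of probability densities on $\mathbb T$ that are at least $\beta/2$ and have $C^\alpha$ norm at most $B_1$. Here $B_1$ exceeds by one the largest such norm in $\mathcal U_s$. If $\hat\theta\notin\mathcal A$, return zero.

The values of $(\varphi,\nabla\varphi)$ for $\theta\in\mathcal A$ lie in a compact set $\mathcal K$ (Lemma 5). For the transport-growth pair, $h$ is entire in $(z,\xi)$. For a general $h$, we cut it off outside a neighborhood of $\mathcal K$ and apply a smooth Fourier cutoff at frequency $N_0$ in $(z,\xi)$, or in $\xi$ alone if $\tau=0$. Near $\mathcal K$ this changes $h$ by $O(1/n)$ in every $C^j$ norm. The estimator uses this modified $h$.

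**(iii) Estimate the Taylor terms.** For each $k\le\lceil\ell\rceil$, divide the second halves of the samples into $k$ groups of nearly equal size. Let $\mathbb P^{k,i}$ be the pair of empirical measures of group $i$, and put

$$\hat\delta^{k,i}_{N_0}=K_{N_0}\mathbb P^{k,i}-\hat\theta,\qquad \hat\delta^{k,i}_N=(K_N-K_{N/2})\mathbb P^{k,i}\quad(N>N_0).$$

Let $\mathcal I_{k,R}$ be the set of dyadic tuples $(N_1,\dots,N_k)\in[N_0,\bar N_R]^k$ with

$$\Theta:=\Big(\frac{R}{\max_iN_i}\Big)^{d/2}\prod_{i=1}^k\Big(\frac{N_i}{N_0}\Big)^{d/2+s}\le1 .\tag{3}$$

With $D^kF$ denoting the mixed directional derivative of order $k$, define

$$\hat F_R=P_RF(\hat\theta)+\sum_{k=1}^{\lceil\ell\rceil}\frac1{k!}\sum_{\mathcal I_{k,R}}P_RD^kF(\hat\theta)\big[\hat\delta^{k,1}_{N_1},\dots,\hat\delta^{k,k}_{N_k}\big].\tag{4}$$

**(iv) Assemble.** For each $R\le N_0$, replace the component $P_RF(\hat\theta)$ of $F(\hat\theta)$ by the projection of $\hat F_R$ onto the $L^2$ ball of radius $\ell$. Repeat with the two halves exchanged, and let $\hat F$ be the average of the two results. This defines $\hat T$, $\hat\lambda$ and $\hat\Gamma$.

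## 4 Minimax optimal rate

### 4.1 Basic assumptions

Our only assumption is $\theta\in\mathcal U_s$, with $s>0$ and $0<\beta<1<B$. Curvature of the potential follows from it. Statements about $\lambda_0$ refer to $\tau=1$. We write

$$\mathfrak R_n(t)=n^{-(1+s+t)/(d+2s)}+n^{-1/2},\qquad s_*=\max\Big\{\frac d4-1,\ \frac{\sqrt{d-1}-1}2\Big\}.$$

Then $\gamma-\frac12$ has the sign of $s-s_*$. Moreover, $\gamma_2<\gamma_1$ exactly when $4s^2<d(1-s)$.

The linearization of the transport problem at $\theta$ is the operator

$$Lu=-\nabla\cdot(\rho A\nabla u)+2\tau\rho u,\qquad \rho=e^{-\tau\varphi}p,\qquad A=(I-\nabla^2\varphi)^{-1}.$$

For $\tau=0$, it acts between functions of mean zero.

### 4.2 Upper bounds and limit laws

**Theorem 1 (Error rates).** *Let $t\ge0$. For all large $n$ and all $\theta\in\mathcal U_s$,*

$$\Big(\mathbb E\|\hat T-T_0\|_{H^{-t}}^2+\mathbb E\|\hat\lambda-\lambda_0\|_{H^{-t}}^2\Big)^{1/2}\le C\big(\mathfrak R_n(t)+\ell^Cn^{-\gamma}\big),$$

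*where $\mathfrak R_n(t)$ is multiplied by $\sqrt\ell$ if $t=d/2-1$. For every summary,*

$$\big(\mathbb E|\hat\Gamma-\Gamma|^2\big)^{1/2}\le C\big(n^{-1/2}+\ell^Cn^{-\gamma}\big).$$

For a summary, let $\chi$ solve $L\chi=p^\iota h_z-\nabla\cdot(p^\iota h_\xi)$, with the derivatives of $h$ evaluated at $(x,\varphi,\nabla\varphi)$. Define the influence functions

$$\zeta_p=e^{-\tau\varphi}\chi+\iota F_h(\theta),\qquad \zeta_q=-e^{-\tau\psi}\,\chi\circ T_0^{-1}.$$

**Theorem 2 (Efficient inference).** *Let $s>s_*$ and $\theta\in\mathcal U_s$. For every summary,*

$$\hat\Gamma-\Gamma=\frac1n\sum_{i=1}^n\Big(\zeta_p(X_i)+\zeta_q(Y_i)-\int\zeta_pp-\int\zeta_qq\Big)+o_P(n^{-1/2}).$$

*Thus $\sqrt n(\hat\Gamma-\Gamma)$ is asymptotically centered normal with variance $\mathrm{Var}_\mu\zeta_p+\mathrm{Var}_\nu\zeta_q$. Evaluating this variance at $\hat\theta$ estimates it consistently. If $\theta$ satisfies the inequalities defining $\mathcal U_s$ strictly, then $\hat\Gamma$ is semiparametrically efficient.*

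*Moreover, for every $t>d/2-1$, the process $\sqrt n(\hat T-T_0,\hat\lambda-\lambda_0)$ converges in law in $H^{-t}$ to a centered Gaussian element.*

### 4.3 Proof outline for the upper bounds

Proposition 8 shows that, for perturbations of frequency at most $N$,

$$\|D^kF(\hat\theta)[\delta_1,\dots,\delta_k]\|_2\le C|\delta_1|_2\prod_{i=2}^k\big(CkN\log^2N\,|\delta_i|_\infty\big).$$

In the norm $|\cdot|_\infty$, the pilot error is about $N_0^{-1-s}$. The Taylor series therefore converges for frequencies up to almost $N_0^{1+s}$, which explains the second cutoff in (2). The first cutoff controls the variance of the quadratic term.

Discarding all frequencies above $\bar N_R$ costs about $\bar N_R^{-1-2s}$ (Lemma 9). At $R=1$, the two cutoffs give the exponents $\gamma_1$ and $\gamma_2$. The number $\Theta$ in (3) is the ratio of the noise bound to the signal bound for one piece of the expansion. Lemma 11 shows that, under the rule $\Theta\le1$, the terms of order $k\ge3$ cost no more than the quadratic term.

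### 4.4 Minimax lower bound

**Definition 1 (Nondegenerate summary).** Evaluate $h_z$ and $h_\xi$ at $(x,0,0)$, and let $\chi_0$ solve $-\Delta\chi_0+2\tau\chi_0=h_z-\nabla\cdot h_\xi$ on $\mathbb T$. The summary is *nondegenerate* if the vector field $V=\iota h_\xi-\nabla\chi_0$ is not identically zero.

For example, let $w\ne0$ be smooth and compactly supported in the open cube.

- The summary $\int_\Omega w\cdot T_0\,dx$ is nondegenerate unless $\nabla\cdot w=0$, in which case it does not depend on $\theta$.
- For $\tau=1$, the summaries $\int_\Omega w\lambda_0\,dx$, $\int_\Omega w\lambda_0^2\,d\mu$ and $\int_\Omega w\cdot T_0\,d\mu$ are always nondegenerate.
- The summary $\int H(x,y)\,d\Pi_0$ is nondegenerate whenever $x\mapsto\nabla_yH(x,x)$ is not a gradient.

**Theorem 3 (Minimax lower bound).** *For every nondegenerate summary and all large $n$,*

$$\inf_{\tilde\Gamma}\sup_{\theta\in\mathcal U_s}\big(\mathbb E|\tilde\Gamma-\Gamma|^2\big)^{1/2}\ge c\big(n^{-1/2}+n^{-\gamma_1}+\ell^{-1-2s}n^{-\gamma_2}\big).$$

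*If $B$ is large enough and $\beta$ is small enough, then for every $t\ge0$ and all large $n$,*

$$\inf_{\tilde T}\sup_{\theta\in\mathcal U_s}\big(\mathbb E\|\tilde T-T_0\|_{H^{-t}}^2\big)^{1/2}\ge c\big(\mathfrak R_n(t)+n^{-\gamma_1}+\ell^{-1-2s}n^{-\gamma_2}\big),$$

*and the same bound holds for $\lambda_0$. The infima are over all estimators.*

Theorems 1 and 3 match up to logarithmic factors, and they give the following threshold.

**Corollary 4 (Root-$n$ threshold).** *A nondegenerate summary can be estimated at rate $n^{-1/2}$ uniformly over $\mathcal U_s$ if $s>s_*$. If $s<s_*$, every estimator is slower by a power of $n$.*

Thus root-$n$ inference can fail already for $d=3$. As $s\downarrow0$, the exponent of a single summary tends to $1/d$, as does the exponent of the whole map in $L^2$.

At $t=1$, the loss for $T_0$ is equivalent to the $L^2$ loss for the potential modulo constants. Linearization suggests the rate $n^{-(2+s)/(d+2s)}$ for this problem. Theorem 3 rules that rate out whenever $s<(\sqrt3-1)/2$.

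## 5 Conclusion

We determined how much averaging can improve the estimation of a transport-growth pair, and located the smoothness at which parametric inference becomes possible. Two nonlinear effects limit the improvement: undetectable correlation between the two densities, and uncertainty about how the map aligns their oscillations.

The exact logarithmic factors, the case $s=s_*$, adaptation to $s$, and general domains remain open. The lower bound does not cover degenerate summaries, such as the transport cost. The estimator was designed for the analysis, and we have not studied its computational cost.

## Appendix A. Related work

**Estimation and inference for transport maps.** The minimax results of [9, 17, 18] for maps concern the $L^2$ loss. Pointwise limit laws on the torus are proved in [16], and rates and a functional limit law for empirical potentials in [8]. The closest work on summaries is that of Kono [12]. For a known reference distribution, it identifies the influence function through a linear elliptic equation and proves efficiency of empirical plug-in estimators, controlling the remainder by bounds on the map error. Our influence function is the two-sample, unbalanced form of that construction.

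**Linearization.** Stability through the linearized Monge-Ampère equation goes back to Loeper [15]. The divergence form with both marginals varying appears in [4] for the balanced problem. Lemma 6 is its periodic and unbalanced version. Regularity of unbalanced potentials is obtained by reduction to the balanced case, as in [6].

**Nonlinear functionals.** Corrections of second and higher order originate in [2, 3, 10, 19], and [10, 19] truncate the higher-order terms across scales. Our use of independent groups for the arguments of each Taylor term follows [11]. The lower bounds use correlated random signs as in [20], and priors with matching moments as in [13].

## Appendix B. Stability bounds

We write $T=T_\varphi$. We use Bernstein's inequality $\|\partial_if\|_r\le\pi N\|f\|_r$ on $\mathcal B_N$. We also use the standard bounds, for $\theta\in\mathcal U_s$ and $\sigma>s$,

$$\|(K_{2N}-K_N)\theta\|_\infty+N|(K_{2N}-K_N)\theta|_\infty\le CN^{-s},\qquad \|K_N\theta\|_{C^\sigma}\le CN^{\sigma-s}.\tag{5}$$

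In particular, $K_N\theta\in\mathcal A$ for all large $N$.

### B.1 Regularity and first variation

**Lemma 5 (Regularity).** *Let $\theta\in\mathcal A$.*

*(a) We have $\|\varphi\|_{C^{2+\alpha}}+\|\psi\|_{C^{2+\alpha}}\le C$, $\nabla T\succeq cI$ and $T^{-1}=\mathrm{id}-\nabla\psi$. The potential is the only normalized $C^2$ solution of*

$$q(T_\varphi)\det\nabla T_\varphi=\lambda_\varphi^2\,p,\qquad \nabla T_\varphi\succ0 .\tag{6}$$

*The map $\theta\mapsto(\varphi,\psi)$ is continuous from the uniform norm on $\mathcal A$ to $C^2$.*

*(b) For noninteger $\sigma>1$, we have $\|\varphi\|_{C^{2+\sigma}}+\|\psi\|_{C^{2+\sigma}}\le C_\sigma\|\theta\|_{C^\sigma}$.*

*Proof.* (a) We use Caffarelli's regularity theory in its periodic form [5]; see also [17, Section 2.2]. It states that if two probability densities on the torus are bounded below and bounded in $C^\alpha$, then their normalized Kantorovich potentials are bounded in $C^{2+\alpha}$, with a constant depending only on these bounds. This gives the $C^{2+\alpha}$ bound for $\tau=0$.

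For $\tau=1$, the potentials are $c$-transforms of each other, so they are uniformly Lipschitz. They are Kantorovich potentials for the marginals $e^{-\varphi}p$ and $e^{-\psi}q$ of $\Pi_0$ [14]. These marginals have equal mass, and the constraint in (1) is an equality at some point. Hence $\varphi$ and $\psi$ are uniformly bounded, and the balanced result applies to the marginals.

Equation (6) follows from the change of variables formula and $\psi(T)=\frac12|\nabla\varphi|^2-\varphi$. It bounds $\det\nabla T$ from below, which gives $\nabla T\succeq cI$.

Conversely, let $\varphi$ solve (6) for any positive continuous densities, and define $\psi$ by the same relation. Since $\frac12|x|^2-\varphi$ is convex, the pair $(\varphi,\psi)$ is feasible, with equality on the graph of $T_\varphi$. Moreover, $T_\varphi$ pushes $\Phi_\tau'(\varphi)p$ forward to $\Phi_\tau'(\psi)q$. Concavity of $\Phi_\tau$ then shows that the pair is optimal. Continuity follows from compactness and uniqueness.

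(b) Put $Q=\|\theta\|_{C^\sigma}^{1/\sigma}$ and fix $x_0$. On the unit ball, the function

$$\tilde\varphi(y)=Q^2\big(\varphi(x_0+y/Q)-\varphi(x_0)-\nabla\varphi(x_0)\cdot y/Q\big)$$

is bounded in $C^{2+\alpha}$ and solves the rescaled equation (6), which is uniformly elliptic. The data $p(x_0+y/Q)$ and $q(T(x_0)+y/Q)$ are bounded in $C^\sigma$. Differentiating the equation and applying interior Schauder estimates bounds $\tilde\varphi$ in $C^{2+\sigma}$ on the half ball. Scaling back gives $\|\nabla^2\varphi\|_{C^\sigma}\le CQ^\sigma$. The argument for $\psi$ is symmetric. ∎

**Lemma 6 (First variation).** *Let $\theta\in\mathcal A$ be smooth. Near $\theta$, the potential depends smoothly on any finite number of smooth mean-zero perturbations $\delta=(\delta_p,\delta_q)$. The derivative $u=D\varphi[\delta]$ satisfies*

$$\int v\,Lu=\int e^{-\tau\varphi}v\,\delta_p-\int e^{-\tau\psi}(v\circ T^{-1})\,\delta_q\qquad(v\in H^1).\tag{7}$$

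*Consequently, for all $\theta,\theta'\in\mathcal A$,*

$$\|\varphi-\varphi'\|_{H^1}+\|F(\theta)-F(\theta')\|_2\le C|\theta-\theta'|_2 .\tag{8}$$

*Proof.* Put $\omega=e^{-\tau\psi\circ T}$ and

$$E(u,\delta)=\omega\big\{(q+\delta_q)(T_{\varphi+u})\det\nabla T_{\varphi+u}-\lambda_{\varphi+u}^2\,(p+\delta_p)\big\}.$$

The cofactor matrix of a Jacobian is divergence free. Therefore

$$\partial_uE(u,\delta)[v]=-\omega\,\nabla\cdot\big[(q+\delta_q)(T_{\varphi+u})\,\mathrm{cof}(\nabla T_{\varphi+u})\nabla v\big]-\tau\omega\lambda_{\varphi+u}^2(p+\delta_p)\big(\nabla(\varphi+u)\cdot\nabla v-2v\big).\tag{9}$$

We have $\omega\lambda_\varphi^2p=\rho$, $\ \omega\,q(T)\,\mathrm{cof}(\nabla T)=\rho A$, and $\nabla\omega=\tau\omega A^{-1}\nabla\varphi$. Hence $\partial_uE(0,0)=L$. The implicit function theorem in $C^{2+\alpha}$ and Lemma 5(a) give smooth dependence, together with

$$Lu=e^{-\tau\varphi}\delta_p-\omega\,\delta_q(T)\det\nabla T .$$

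This is (7). Coercivity of $L$ then yields $\|u\|_{H^1}\le C|\delta|_2$. For a summary we also use $|\int F_h\delta_p|\le\|\nabla F_h\|_2|\delta_p|_2$. Integration along a segment proves (8) for smooth pairs. Mollification and continuity extend it to $\mathcal A$. ∎

For $\eta\in L^2$, let $\chi$ solve $L\chi=\eta h_z-\nabla\cdot(\eta h_\xi)$. Taking $v=\chi$ in (7) gives

$$\int\eta\,DF_h[\delta]=\int e^{-\tau\varphi}\chi\,\delta_p-\int e^{-\tau\psi}(\chi\circ T^{-1})\,\delta_q .\tag{10}$$

In particular, $D\Gamma[\delta]=\int\zeta_p\delta_p+\int\zeta_q\delta_q$.

### B.2 Stability to all orders

In this subsection, $\theta\in\mathcal A$ is smooth, $q\in\mathcal B_N$, and $N\ge2$. Write $[\cdot]_\alpha$ for the Hölder seminorm, and let $\|f\|_{(N)}=\|f\|_\infty+N^{-\alpha}[f]_\alpha$. Let $X$ and $Y$ be the complex spaces $C^{2+\alpha}$ and $C^\alpha$, restricted to mean zero if $\tau=0$, with the norms

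$$\|u\|_X=N\|u\|_{C^1}+\|\nabla^2u\|_{(N)},\qquad \|f\|_Y=\|f\|_{(N)}+N\inf\{\|W\|_\infty+\|v\|_\infty:f=\nabla\cdot W+v\}.$$

**Lemma 7.** *We have $\|L^{-1}\|_{Y\to X}\le C\log N$.*

*Proof.* The coefficients of $L$ are bounded in $C^\alpha$. If $Lw=g$ on a ball $\mathbb B$ with center $x_0$ and radius $\varrho\le1/2$, then

$$|w(x_0)|+|\nabla w(x_0)|\le C\big(\varrho^{-d/2}\|w\|_{H^1(\mathbb B)}+\varrho\|g\|_{L^\infty(\mathbb B)}\big).\tag{11}$$

This follows by applying the interior estimates [7, Theorems 8.17 and 8.32] and Poincaré's inequality to $w$ minus its mean over $\mathbb B$.

Let $Lu=f$ with $\|f\|_Y\le1$. Write $f=\nabla\cdot W+v$ with $\|W\|_\infty+\|v\|_\infty\le2/N$, and fix $x_0$. Let $W_0$ be the restriction of $W$ to the ball of radius $1/N$ around $x_0$. For $1\le j\le C\log N$, let $W_j$ be its restriction to the points at distance in $[2^{j-1}/N,2^j/N)$. Then

$$u=L^{-1}v+\sum_ju_j,\qquad u_j=L^{-1}\nabla\cdot W_j .$$

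The energy estimate gives $\|u_j\|_{H^1}\le C(2^j/N)^{d/2}/N$ and $\|L^{-1}v\|_{H^1}\le C/N$. For $j\ge1$, we have $Lu_j=0$ on a ball around $x_0$ of radius comparable to $2^j/N$. On the ball of radius $1/N$, the function $Lu_0=f-v$ is bounded by $2$. By (11), each term contributes at most $C/N$ at $x_0$. Hence $N\|u\|_{C^1}\le C\log N$.

In nondivergence form, $Lu=-\rho A:\nabla^2u-\mathbf b\cdot\nabla u+2\tau\rho u$, where $\mathbf b=\mathrm{cof}(\nabla T)\nabla(\omega\,q(T))$. Bernstein's inequality gives $\|\mathbf b\|_{(N)}\le CN$. Apply the Schauder estimate [7, Theorem 6.2] to $u-u(x_0)$ on balls of radius $1/N$. This gives $\|\nabla^2u\|_{(N)}\le C(\|f\|_{(N)}+N\|u\|_{C^1})$. ∎

Call $h$ *$N$-analytic* if it extends holomorphically in $(z,\xi)$ to the complex $1/N$-neighborhood of $\mathcal K$, with each derivative bounded there independently of $N$. The function used by the estimator is $N$-analytic for all $N\ge N_0$, uniformly in $n$. Indeed, either it is a fixed entire function, or it has exponential type $O(N_0)$ and bounded derivatives at real points.

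**Proposition 8 (Stability to all orders).** *Let $h$ be $N$-analytic. On complex mean-zero pairs in $\mathcal B_N$, the map $\delta\mapsto F(\theta+\delta)\in L^2$ extends holomorphically to the ball $|\delta|_\infty<c/(N\log^2N)$, and it is bounded there by $C$. For all $k\ge1$ and all mean-zero pairs $\delta_i$ in $\mathcal B_N$,*

$$\|D^kF(\theta)[\delta_1,\dots,\delta_k]\|_2\le C|\delta_1|_2\prod_{i=2}^k\big(CkN\log^2N\,|\delta_i|_\infty\big).\tag{12}$$

*Proof.* Give the perturbations the norm $\|\delta\|_Z=N|\delta|_\infty$. Bernstein's inequality gives $\|\delta\|_{(N)}\le C\|\delta\|_Z$.

*Step 1: bounds on $E$.* Trigonometric polynomials are entire and $C^\alpha$ is a Banach algebra, so $E:X\times Z\to Y$ is holomorphic. Let $\|u\|_X,\|\delta\|_Z\le1$ and $g\in\mathcal B_N$. Expanding $g(T-\nabla u)$ around $T$ and using Bernstein's inequality, we obtain

$$\|g(T_{\varphi+u})\|_r\le\sum_{\mathbf j\in\mathbb N_0^d}\frac{N^{-|\mathbf j|}}{\mathbf j!}\|(\partial^{\mathbf j}g)(T)\|_r\le C\|g\|_r,\qquad r\in\{2,\infty\}.\tag{13}$$

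Applying this also to $\nabla g$ gives $\|g(T_{\varphi+u})\|_{(N)}\le C\|g\|_\infty$. Hence $\|E\|_{(N)}\le C$.

Next put $(W_p,W_q)=\nabla\Delta^{-1}\delta$. Piola's identity states that $\delta_q(T)\det\nabla T=\nabla\cdot[\mathrm{cof}(\nabla T)W_q(T)]$. Combining it with (6) and the differentiation rule used in (9), we get

$$\frac E\omega=\nabla\cdot\Big[\mathrm{cof}(\nabla T)W_q(T)-\int_0^1(q+\delta_q)(T_{\varphi+ru})\,\mathrm{cof}(\nabla T_{\varphi+ru})\nabla u\,dr\Big]-\lambda_\varphi^2\,\nabla\cdot W_p-(\lambda_{\varphi+u}^2-\lambda_\varphi^2)(p+\delta_p).$$

The bracket, the field $W_p$ and the last term are uniformly $O(1/N)$. The functions $\omega$ and $\lambda_\varphi$ are bounded in $C^1$. Therefore $\|E\|_Y\le C$ on the product of the unit balls.

*Step 2: the fixed point.* Since $E(0,0)=0$, Cauchy's estimates give, on the balls of radius $1/4$,

$$\|E(0,\delta)\|_Y\le C\|\delta\|_Z,\qquad \|\partial_uE(u,\delta)-L\|_{X\to Y}\le C(\|u\|_X+\|\delta\|_Z).$$

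Choose $c_1$ small and then $c$ small. By Lemma 7, if $\|\delta\|_Z<c/\log^2N$, then $u\mapsto u-L^{-1}E(u,\delta)$ is a $\frac12$-contraction of the ball $\|u\|_X\le c_1/\log N$. Its fixed point $u(\delta)$ is a uniform limit of holomorphic iterates, so it is holomorphic.

For real $\delta$, the fixed point is real and $\nabla T_{\varphi+u}\succ0$. Thus $\varphi+u$ solves (6) for $\theta+\delta$ and is its potential. Substitution in $h$ gives the bounded extension of $F$.

*Step 3: the derivative in $L^2$.* The function $v=Du(\delta)[\delta']$ solves $\partial_uE[v]=-\partial_\delta E[\delta']$. The coefficients in (9) differ from their values at $(0,0)$ by $O(\|u\|_X+\|\delta\|_Z)$ in the uniform norm. So $\partial_uE:H^1\to H^{-1}$ is a small perturbation of $L$, and its inverse is bounded by $C$. Moreover,

$$\partial_\delta E[\delta']=\omega\big\{\nabla\cdot[\mathrm{cof}(\nabla T_{\varphi+u})W_q'(T_{\varphi+u})]-\lambda_{\varphi+u}^2\,\nabla\cdot W_p'\big\},$$

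whose $H^{-1}$ norm is at most $C|\delta'|_2$ by (13). Hence $\|v\|_{H^1}\le C|\delta'|_2$. As in Lemma 6, it follows that $\|DF(\theta+\delta)[\delta']\|_2\le C|\delta'|_2$ on the whole complex ball.

Finally, apply Cauchy's formula to $DF(\theta+\sum_{i\ge2}z_i\delta_i)[\delta_1]$ on the polydisc $|z_i|\le c/(kN\log^2N\,|\delta_i|_\infty)$. This gives (12). ∎

### B.3 Removing high frequencies

**Lemma 9 (Truncation).** *Let $\theta\in\mathcal U_s$, let $m>s+1$ be an integer, let $N$ be a large dyadic number, and let $h$ be $N$-analytic. For $R\le N$,*

$$\|P_R(F(\theta)-F(K_N\theta))\|_2\le C_mN^{-1-s}\big\{(R/N)^m+N^{-s}\log^2N\big\}.$$

*Moreover, $\|F(\theta)-\sum_{R\le N}P_RF(\theta)\|_2\le CN^{-1-s}$.*

*Proof.* Put $\delta=(K_{2N}-K_N)\theta$. By (5) and by (12) with $k=2$, applied along the segment from $K_N\theta$ to $K_{2N}\theta$,

$$\|F(K_{2N}\theta)-F(K_N\theta)-DF(K_N\theta)[\delta]\|_2\le CN^{-1-2s}\log^2N .$$

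We now bound the linear term. All objects below refer to the base point $K_N\theta$. Let $Q=N^{1-s/m}$. Lemma 5(b) with $\sigma=m\pm\frac12$, together with (5) and interpolation, bounds $\nabla^2\varphi$, $\nabla^2\psi$ and $p$ by $CQ^m$ in $C^m$. These functions are uniformly bounded, so their derivatives of order $j\le m$ are $O(Q^j)$. By the chain rule, the same holds for $\rho$, $\rho A$, $\nabla T^{-1}$, $h_z$, $h_\xi$ and $\nabla F_h$.

Let $\chi$ be as in (10). Differentiating its equation $j\le m$ times and using coercivity gives

$$\|\nabla^j\chi\|_{H^1}\le C\sum_{i\le j}Q^{j-i}\|\nabla^i\eta\|_2+C\sum_{i<j}Q^{j-i}\|\nabla^i\chi\|_{H^1}.$$

By induction and interpolation, $\sum_{j\le m}Q^{m-j}\|\nabla^j\chi\|_{H^1}\le C(Q^m\|\eta\|_2+\|\eta\|_{H^m})$. The product and chain rules give the same bound for the $H^{m+1}$ norms of $e^{-\tau\varphi}\chi$ and $e^{-\tau\psi}\chi\circ T^{-1}$.

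The frequencies of $\delta$ exceed $N/2$, so $\|\delta\|_{H^{-m-1}}\le CN^{-m-1-s}$. Therefore (10) yields

$$\Big|\int\eta\,DF_h[\delta]\Big|\le CN^{-1-s}\big(N^{-s}\|\eta\|_2+N^{-m}\|\eta\|_{H^m}\big).$$

For a field, take $\eta$ in the range of $P_R$. For a summary, take $\eta=p^\iota$, which has $H^m$ norm at most $CQ^m$. The remaining term satisfies $|\int F_h\delta_p|\le CQ^mN^{-m-1-s}=CN^{-1-2s}$.

Summing over $N,2N,4N,\dots$ proves the first claim. The second follows from (8) and $\|F(K_N\theta)\|_{H^{m+1}}\le CN^{m-s}$. ∎

## Appendix C. Proofs of Theorems 1 and 2

The modification of $h$ changes the target by $O(1/n)$, so we work with the modified $h$. It suffices to analyze one of the two averaged estimators.

### C.1 Pilot and noise

Let $\mathcal G$ be the event $|\hat\theta-K_{N_0}\theta|_\infty\le\ell N_0^{-1-s}$. The kernel of $\nabla\Delta^{-1}K_{N_0}$ has squared $L^2$ norm $O(N_0^{d-2})$ and supremum $O(N_0^{d-1})$. The supremum of an element of $\mathcal B_N$ is comparable to its maximum on a grid of $CN^d$ points. Bernstein's probability inequality and a union bound therefore give $\mathbb P(\mathcal G^c)\le Cn^{-2}$.

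By step (iv), the error is always $O(\ell^2)$, so $\mathcal G^c$ is negligible. On $\mathcal G$ we have $\|\hat\theta-\theta\|_{C^\alpha}\le C\ell N_0^{\alpha-s}$, so $\hat\theta\in\mathcal A$ for large $n$.

We now condition on a pilot in $\mathcal G$, and write $\|\cdot\|_{\mathbb E}$ for the conditional root mean squared norm. Let $\delta_N$ be the conditional mean of $\hat\delta_N=\hat\delta_N^{k,i}$. Then

$$|\delta_N|_\infty\le C\ell N^{-1-s},\qquad \sum_{N_0\le N\le\bar N_R}\delta_N=K_{\bar N_R}\theta-\hat\theta .\tag{14}$$

**Lemma 10 (Noise).** *Let $N_0\le N\le\bar N_R$, and let $\mathcal L$ be a linear map from mean-zero pairs in $\mathcal B_N$ to a Hilbert space.*

*(a) If $\|\mathcal L\delta\|\le|\delta|_\infty$ for all $\delta$, then $\|\mathcal L\hat\delta_N\|_{\mathbb E}\le C\ell N^{-1-s}(N/N_0)^{d/2+s}$.*

*(b) Suppose that $\|\mathcal L\delta\|\le|\delta|_2$ for all $\delta$ and that $\mathcal L$ has rank at most $CR^d$. Then*

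$$\|\mathcal LK_N(\mathbb P^{k,i}-\theta)\|_{\mathbb E}\le C\sqrt{k/n}\,R^{d/2-1},\qquad \|\mathcal L(\hat\delta_N-\delta_N)\|_{\mathbb E}\le C\sqrt{k/n}\,R^{d/2}N^{-1}\quad(N>N_0).$$

*Proof.* Let $\Lambda$ be the relevant Fourier multiplier. Let $\Xi$ be a pair of independent Gaussian white noises with the constant mode removed. We have $\mathrm{Var}\,g(X_1)\le B\|g-\int g\|_2^2$, and similarly for $Y_1$. Summing over an orthonormal basis of the target space gives

$$\mathbb E\|\mathcal L\Lambda(\mathbb P^{k,i}-\theta)\|^2\le\frac{Ck}n\|\mathcal L\Lambda\|_{\mathrm{HS}}^2=\frac{Ck}n\mathbb E\|\mathcal L\Lambda\Xi\|^2,$$

where the Hilbert-Schmidt norm is taken on mean-zero pairs in $L^2$.

(a) The Gaussian field $\nabla\Delta^{-1}\Lambda\Xi$ has pointwise variance $O(N^{d-2})$. Using the grid, $\mathbb E|\Lambda\Xi|_\infty^2\le C\ell N^{d-2}$. The claim follows from (14), $k\le2\ell$ and $n\ge N_0^{d+2s}$.

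(b) If $N>N_0$ and $\Lambda=K_N-K_{N/2}$, then $\mathcal L\Lambda$ has operator norm $O(1/N)$ and rank $O(R^d)$. This gives the second bound. For $\Lambda=K_N$, the modes $0<|j|_\infty\le R$ contribute at most $C\sum|j|^{-2}\le CR^{d-2}$ to the squared Hilbert-Schmidt norm. On the other modes the operator norm is $O(1/R)$, so they also contribute $O(R^{d-2})$. ∎

### C.2 One piece of the expansion

**Lemma 11.** *Let $k\ge2$, and let $(N_1,\dots,N_k)\in[N_0,\bar N_R]^k$ be dyadic. Estimate $P_RD^kF(\hat\theta)[\delta_{N_1},\dots,\delta_{N_k}]$ as in (4) if $\Theta\le1$, and by zero otherwise. The root mean squared error is at most*

$$(C\ell^4)^k\big\{\ell^{-11(k-2)}\bar N_R^{-1-2s}+\ell^{-11(k-1)}R^{d/2-1}n^{-1/2}\big\}.$$

*Proof.* By symmetry of $D^kF$, assume $N_1\ge\dots\ge N_k$. Put

$$a_i=N_1N_i^{-1-s},\qquad b_i=a_i(N_i/N_0)^{d/2+s},\qquad S=N_1^{-1}\prod_ia_i .$$

By (2), $a_i\le\ell^{-11}$. We apply (12) with $N=N_1$. By symmetry, any one argument may carry the norm $|\cdot|_2$. If the piece is discarded, (14) bounds the error by $(C\ell^4)^kS$.

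If the piece is kept, its error is the sum over $i$ of

$$P_RD^kF(\hat\theta)\big[\delta_{N_1},\dots,\delta_{N_{i-1}},\ \hat\delta_{N_i}^{k,i}-\delta_{N_i},\ \hat\delta_{N_{i+1}}^{k,i+1},\dots,\hat\delta_{N_k}^{k,k}\big].$$

First fix the later arguments and apply Lemma 10(b) to argument $i$. Then apply Lemma 10(a) to the later arguments one at a time. The groups are independent, so at each step the Hilbert space can be taken to be the space of square-integrable $L^2$-valued functions of the groups already treated. The term is thus bounded by

$$(C\ell^4)^k\,e_i\prod_{j<i}a_j\prod_{j>i}b_j,\qquad e_i=\begin{cases}R^{d/2-1}n^{-1/2},&N_i=N_0,\\ R^{d/2}N_i^{-1}n^{-1/2},&N_i>N_0.\end{cases}$$

If $N_i=N_0$, then $b_j=a_j$ for $j>i$, and we obtain the second term in the statement.

If $N_i>N_0$, then $e_i\le N_1^{-1}(R/N_i)^{d/2}b_i$. We also have $a_j\le b_j$ and $a_1N_i^{-d/2}\le b_1N_1^{-d/2}$. Hence the term is at most $(C\ell^4)^kS\Theta$.

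It remains to prove

$$S\min\{1,\Theta\}\le\ell^{-11(k-2)}\bar N_R^{-1-2s}.$$

Let $x=\bar N_R/N_0$ and $y=N_1/N_0\in[1,x]$. By (2), $(R/N_0)^{d/2}\le x^{-d/2-2s}$. For $k=2$ this gives

$$S\Theta=R^{d/2}N_2^{d/2-1}N_0^{-d-2s}\le\bar N_R^{-1-2s}.$$

For $k\ge3$, put $\vartheta=(1+s)/(d/2+s)\in(0,1)$ and $\kappa=\vartheta d/2<1+s$. Then $\vartheta(d/2+2s)=2+2s-\kappa$, and

$$S\min\{1,\Theta\}\le S\Theta^\vartheta=N_0^{-1-ks}y^{k-1-\kappa}(R/N_0)^\kappa\le\bar N_R^{-1-2s}\,N_0^{-(k-2)s}\,y^{k-1-\kappa}x^{\kappa-1}.$$

By monotonicity in $y$,

$$y^{k-1-\kappa}x^{\kappa-1}\le\max\{x^{k-2},x^{\kappa-1}\}\le\max\{x,x^s\}^{k-2}.$$

Finally, (2) gives $N_0^{-s}x\le\ell^{-11}$ and $N_0^{-s}x^s\le N_0^{-4s^2/(d+4s)}$. The last quantity is at most $\ell^{-11}$ for large $n$. ∎

### C.3 Proof of Theorem 1

By (14) and (2), $|K_{\bar N_R}\theta-\hat\theta|_\infty\le C\ell^{-10}/\bar N_R$. This is $O(\ell^{-8})$ times the radius in Proposition 8. By Cauchy's estimates, the Taylor polynomial of order $\lceil\ell\rceil$ at $\hat\theta$ approximates $F(K_{\bar N_R}\theta)$ within $C/n$ in $L^2$.

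For $k=1$, (2) shows that every tuple satisfies $\Theta\le1$. The first-order error is therefore

$$Z_R=P_RDF(\hat\theta)\big[K_{\bar N_R}(\mathbb P^{1,1}-\theta)\big],$$

and Lemma 10(b) gives $\|Z_R\|_{\mathbb E}\le CR^{d/2-1}n^{-1/2}$.

There are at most $(C\ell)^k$ tuples of order $k$. Sum Lemma 11 over these tuples and over $k\ge2$, and add the bound of Lemma 9 with $m>s+t+1$. We obtain

$$\|\hat F_R-P_RF(\theta)-Z_R\|_{\mathbb E}\le C\Big\{\ell^{10}\bar N_R^{-1-2s}+\bar N_R^{-1-s}(R/\bar N_R)^m+\ell^{-1}R^{d/2-1}n^{-1/2}\Big\}.\tag{15}$$

The projection in step (iv) does not increase the error, because $\|F(\theta)\|_2\le\ell$ for large $n$. By (2),

$$\bar N_R^{-1-2s}\le C(R^{d/2}/n)^{\gamma_1}+C\ell^{11(1+2s)}n^{-\gamma_2}.\tag{16}$$

Taking $R=1$ proves the bound for summaries.

For a field, multiply the error at level $R$ by $R^{-t}$ and sum the squares over the dyadic $R\le N_0$.

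- The terms $R^{d/2-1-t}n^{-1/2}$ contribute $C\mathfrak R_n(t)$, with an extra factor $\sqrt\ell$ if $t=d/2-1$.
- Since $\bar N_R\ge N_0$ and $m>t$, the middle term of (15) contributes $CN_0^{-1-s-t}$.
- The quantity $R^{-t}(R^{d/2}/n)^{\gamma_1}$ is monotone in $R$, with endpoint values $n^{-\gamma_1}$ and $O(N_0^{-1-2s-t})$. By (16), the first term of (15) contributes at most $\ell^Cn^{-\gamma}+CN_0^{-1-s-t}$.

At frequencies above $N_0$, the estimator equals $F(\hat\theta)$. By (8), its error there is at most $CN_0^{-t}|\hat\theta-\theta|_2$. Since

$$\mathbb E|\hat\theta-\theta|_2^2\le C(N_0^{d-2}/n+N_0^{-2-2s})\le CN_0^{-2-2s},$$

this part also contributes $C\mathfrak R_n(t)$. ∎

### C.4 Proof of Theorem 2

Suppose that $\theta'\to\theta$ uniformly within $\mathcal A$. By Lemma 5(a), the coefficients of $L$ converge uniformly, so $\chi$ converges in $H^1$. Hence $\zeta=(\zeta_p,\zeta_q)$ converges in $L^2$. The same holds if $h$ also converges in $C^1$. In particular, the influence functions $\hat\zeta$ computed at $\hat\theta$ converge to $\zeta$ in $L^2$ in probability. This proves consistency of the variance estimate.

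For $s>s_*$ and fixed $R$, the right-hand side of (15) is $o(n^{-1/2})$ by (16). The projection in step (iv) is inactive with probability tending to one. For a summary,

$$Z_1=\int K_{\bar N_1}\hat\zeta\cdot d(\mathbb P^{1,1}-\theta).$$

The functions $K_{\bar N_1}\hat\zeta$ depend only on the pilot and converge to $\zeta$ in $L^2$ in probability. By the conditional Chebyshev inequality, replacing them by $\zeta$ changes $Z_1$ by $o_P(n^{-1/2})$. Averaging over the two halves gives the stated expansion. Since $\zeta$ is even, the random signs attached to the observations do not affect it.

Let $\delta$ be smooth, even and of mean zero. Integrate the formula for $D\Gamma$ along mollified segments and use continuity of $\zeta$. This shows that $r\mapsto\Gamma(\theta+r\delta)$ has derivative $\int\zeta_p\delta_p+\int\zeta_q\delta_q$ at zero. If the inequalities defining $\mathcal U_s$ are strict, these paths lie in the model for small $r$, and their scores are dense in $L^2_0(\mu)\oplus L^2_0(\nu)$. The centered $\zeta$ is therefore the efficient influence function. Asymptotic linearity in this function is equivalent to efficiency [23, Lemma 25.23].

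Using (10), the same argument gives joint asymptotic normality of any finite set of Fourier coefficients of $\sqrt n(\hat T-T_0,\hat\lambda-\lambda_0)$. Choose $t'\in(d/2-1,t)$. By Theorem 1, the process is bounded in probability in $H^{-t'}$, which embeds compactly in $H^{-t}$. The process is therefore tight in $H^{-t}$, and it converges. ∎

## Appendix D. Proof of Theorem 3

### D.1 Expansion near the uniform pair

Fix a nondegenerate summary, and relabel the coordinates so that $V_1\not\equiv0$. By the symmetry of $h$, the function $V_1$ is odd in $x_1$ and even in the other coordinates. Put

$$\tilde h(x,z,\xi)=\chi_0(x-\xi)\,e^{\tau(|\xi|^2/2-2z)},\qquad G_0=h+\tilde h,\qquad G_1=\iota h+\tilde h,\qquad J=(\varphi,\nabla\varphi).$$

Since $T_\#(\lambda_\varphi^2p)=q$, we have $\int\tilde h(x,J)\,p=\int\chi_0q$. Hence

$$\Gamma=\int G_0(x,J)+\int G_1(x,J)(p-1)-\int\chi_0q .\tag{17}$$

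Let primes denote derivatives in $(z,\xi)$. The definitions of $\chi_0$ and $V$ give

$$\int G_0'(x,0)\cdot(u,\nabla u)=0\quad\text{for all }u\in H^1,\qquad \partial_\xi G_1(x,0)=V(x).\tag{18}$$

**Lemma 12.** *Let $\theta\in\mathcal A$ be smooth, with $\|\theta-(1,1)\|_\infty\le\varepsilon\le1$. Then $\|\varphi\|_{C^2}\le C\varepsilon^c$. Moreover, for smooth $U=(U_p,U_q)$, the function $u=D\varphi[-\Delta U]$ satisfies*

$$\|u-U_p+U_q\circ T\|_{H^1}\le C\big(\varepsilon^c\|U\|_{H^1}+\|U\|_2\big).$$

*Proof.* The potential of the uniform pair is zero, so (8) gives $\|\varphi\|_{H^1}\le C\varepsilon$. Interpolation with the $C^{2+\alpha}$ bound proves the first claim. It follows that $\psi$ is $O(\varepsilon^c)$ in $C^1$.

Put $\tilde u=U_p-U_q\circ T$. Integrating by parts in (7) and changing variables in its last term, we get

$$\int v\,Lu=\int\nabla\tilde u\cdot\nabla v+O\big(\varepsilon^c\|U\|_{H^1}\|v\|_{H^1}\big).$$

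Since $\rho A=I+O(\varepsilon^c)$, the same formula holds for $\int v\,L\tilde u$, with an additional error $O(\|U\|_2\|v\|_2)$. The claim follows from coercivity and $|\int\tilde u|\le C\|U\|_2$. ∎

For $1/\varrho\in\mathbb N$, divide $\Omega$ into cells $x_j+\varrho[0,1]^d$. For $g\in C_c^\infty((0,1)^d)$ and $|\sigma_j|\le1$, define

$$U[g,\sigma](x)=\varepsilon\varrho^2\sum_j\sigma_j\,g\big((x-x_j)/\varrho\big),$$

and extend it evenly. We take $\varepsilon\le c_0\varrho^s$, so that $\|\Delta U\|_{C^s}\le Cc_0$. The constant $c_0$ is chosen small enough that all densities below belong to $\mathcal U_s$. All error terms are uniform in $\sigma$.

### D.2 Hidden correlation: the bound $n^{-\gamma_1}$

Take $1/\varrho=\lceil n^{2/(d+4s)}\rceil$ and $\varepsilon=c_0\varrho^s$. Fix a closed cube $\mathcal Q\subset\Omega$ on which $V_1$ does not vanish. Let $\sigma_j$ be independent uniform signs on the cells inside $\mathcal Q$, and zero on the other cells.

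Choose $g_0\ne0$ radial about the center of the unit cube. Put $g_1=\partial_1^{\lceil s\rceil}g_0$ and $g_2=-\partial_1\Delta g_1$. Integration by parts and parity give $\int\nabla g_2\,\Delta g_1=c_ge_1$ with $c_g>0$. The two priors are

$$(p,q)=(1-\Delta U_p,\ 1-\Delta U_q),\qquad U_p=U[g_1,\sigma],\qquad U_q=\pm U[g_2,\sigma].$$

**Separation.** Along the segment from $(1,1)$ to $\theta$, (8) gives $\|J\|_2\le C\varepsilon\varrho$. Together with $\|\varphi\|_{C^2}\to0$ and $\|U_q\|_{C^2}\le C\varepsilon$, this yields $\|U_q\circ T-U_q\|_{H^1}=o(\varepsilon\varrho)$. Integrating Lemma 12 along the segment gives

$$\|\varphi-U_p+U_q\|_{H^1}=o(\varepsilon\varrho).$$

The moments of $g_1$ and $g_2$ of order less than $\lceil s\rceil$ vanish. So the integral of a fixed smooth function against $p-1$ or $q-1$ is $O(\varepsilon\varrho^{2+s})=o(\varepsilon^2\varrho)$. Expanding (17) and using (18), we obtain

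$$\Gamma(\theta)=\Gamma(1,1)-\int V\cdot\nabla U_p\,\Delta U_p+\int V\cdot\nabla U_q\,\Delta U_p+o(\varepsilon^2\varrho).$$

The first integral does not depend on any of the signs. The second equals $\pm\varepsilon^2\varrho\,(c_g\int_{\mathcal Q}V_1\,dx+o(1))$. Thus the values of $\Gamma$ under the two priors are separated by $c\varrho^{1+2s}\ge cn^{-\gamma_1}$.

**Indistinguishability.** Let $\sigma'$ be an independent copy of $\sigma$. For either mixture, the second moment of its likelihood ratio against the uniform pair is at most

$$\mathbb E\exp\Big(Cn\varepsilon^2\varrho^d\sum_j\sigma_j\sigma_j'\Big)\le\exp(Cn^2\varepsilon^4\varrho^d)\le\exp(Cc_0^4).$$

For small $c_0$, the two mixtures are therefore within total variation distance $1/2$. Thresholding an estimator gives a test between them, so its maximal risk is at least $cn^{-\gamma_1}$.

### D.3 Hidden alignment: the bound $\ell^{-1-2s}n^{-\gamma_2}$

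We add known oscillations to both densities. We then hide a displacement equal to an even or an odd number of half wavelengths.

**Construction.** Let $w$ be a Fourier partial sum of $V_1$ with $c_w:=\int wV_1>0$. It has the same parities as $V_1$. Fix a small $\epsilon_0>0$, and choose $g\in C_c^\infty((0,1)^d)$ with $|\partial_1g|=1$ outside a set of measure $\epsilon_0$. A smoothed tent in $x_1$ times a cutoff in the other variables has this property. Put

$$1/\varrho=\lceil n^{1/(d+2s)}\rceil,\quad \bar k=\lceil\ell\rceil,\quad M=\pi\bar k\lceil c_0^{-1}\varrho^{-1-s}\rceil,\quad \varepsilon=\frac{\pi\bar k}{M\varrho},\quad a=c_0M^{-s}.$$

For integers $k_j\in\{0,\dots,\bar k\}$, let $U=U[g,(k_j/\bar k)]$. For $r=(r_1,r_2)\in[-1,1]^2$, let

$$p=1-\Delta U+r_1\delta_p,\qquad q=1+r_2\delta_q,\qquad \delta_p=a\,w(x)\sin(Mx_1),\qquad \delta_q=a\cos(Mx_1).$$

For large $n$, the functions $\delta_p$ and $\delta_q$ are even mean-zero elements of $\mathcal B_M$, and their norms $|\cdot|_\infty$ are $O(a/M)$. Also, $(p,q)\in\mathcal U_s$ and $\|(p,q)-(1,1)\|_\infty\le C\varepsilon$.

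Under the first prior, the $k_j$ are independent $\mathrm{Bin}(\bar k,\frac12)$ variables conditioned to be even. Under the second, they are conditioned to be odd. The two laws have the same moments of order $i<\bar k$, because $\sum_k(-1)^k\binom{\bar k}kk^i=0$.

**Separation.** Let subscripts on $J$ denote derivatives in $r_1$ and $r_2$. Lemma 6 gives $\|J_1\|_2+\|J_2\|_2\le Ca/M$. Proposition 8, applied to the components of $J$ on which $G_0$ and $G_1$ depend, gives $\|J_{12}\|_2\le Ca^2M^{-1}\log^2M$. Differentiating (17) and using (18),

$$\partial_{r_1}\partial_{r_2}\Gamma=\int\big[G_0'(x,J)-G_0'(x,0)+(p-1)G_1'(x,J)\big]\cdot J_{12}+\int\big[G_0''+(p-1)G_1''\big](J_1,J_2)+\int G_1'(x,J)\cdot J_2\,\delta_p .$$

The first integral is $O(\varepsilon a^2M^{-1}\log^2M)$, and the second is $O(a^2M^{-2})$. Both are $o(a^2/M)$.

For the third, let $T^1$ be the first component of $T$. Lemma 12 with $U_p=0$ and $U_q=aM^{-2}\cos(Mx_1)$ gives

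$$J_2=\big(0,\ aM^{-1}\sin(MT^1)\,e_1\big)+o(a/M)\qquad\text{in }L^2 .$$

At $r=0$, integrating Lemma 12 from the uniform pair gives

$$\|\varphi-U\|_{H^1}\le C(\varepsilon^c+\varrho)\,\varepsilon\varrho=o(1/M),$$

since $\varepsilon\varrho=\pi\bar k/M$ and $\bar k$ is only logarithmic in $n$. By (8), varying $r$ changes $\varphi$ by $O(a/M)$ in $H^1$. Thus $MT^1=Mx_1-M\partial_1U+o(1)$ in $L^2$, uniformly in $r$. Using (18) again,

$$\partial_{r_1}\partial_{r_2}\Gamma=\frac{a^2}M\Big(\int wV_1\sin(Mx_1-M\partial_1U)\sin(Mx_1)+o(1)\Big)=\frac{a^2}{2M}\Big(\int wV_1\cos(M\partial_1U)+o(1)\Big).$$

In the last step, the term with phase $2Mx_1-M\partial_1U$ is $O(\varepsilon+1/M)$ by one integration by parts.

On cell $j$, we have $\cos(M\partial_1U)=(-1)^{k_j}$ outside a fraction $\epsilon_0$ of the cell. The last integral is therefore $\pm c_w+O(\epsilon_0)$ under the two priors. For small $\epsilon_0$, the mixed difference

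$$\mathcal D=\sum_{r\in\{-1,1\}^2}r_1r_2\,\Gamma(r)=\int_{[-1,1]^2}\partial_{r_1}\partial_{r_2}\Gamma\,dr$$

is at least $ca^2/M$ under the first prior, and at most $-ca^2/M$ under the second.

**Indistinguishability.** Draw $(k_j)$ once. Given this draw, generate four independent data sets, one for each $r\in\{-1,1\}^2$. The law of the $Y$-observations does not depend on $(k_j)$. Neither does the law of the cell labels of the $4n$ $X$-observations, because $\int\Delta g=0$.

Condition on the labels, and let $n_j$ be the number of observations in cell $j$. Each mixture is then a product over cells. Relative to its law at $k_j=0$, observation $i$ in cell $j$ has density $1+(k_j/\bar k)f_i$, where $f_i$ is centered under that law and $|f_i|\le C\varepsilon$.

Products of the $f_i$ over distinct sets of observations are orthogonal, and the prior moments below order $\bar k$ agree. So the squared $L^2$ distance between the two mixture densities in cell $j$ is at most

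$$\sum_{i\ge\bar k}\binom{n_j}i(C\varepsilon)^{2i}.$$

We have $\mathbb E\binom{n_j}i\le(8n\varrho^d)^i/i!$ and $n\varrho^d\varepsilon^2\le1$. By subadditivity over cells and Jensen's inequality, the total variation distance between the two mixtures is at most

$$\varrho^{-d}\Big(\sum_{i\ge\bar k}\frac{C^i}{i!}\Big)^{1/2}\longrightarrow0 .$$

Apply any estimator of $\Gamma$ to the four data sets and form the mixed difference. The mean absolute error for $\mathcal D$ is at most four times the maximal risk of the estimator. The sign of the result is a test between the two priors. Hence the maximal risk is at least

$$ca^2/M\ge cM^{-1-2s}\ge c\,\ell^{-1-2s}n^{-\gamma_2}.$$

### D.4 The linear terms

By Section D.2, $\Gamma$ takes different values at two fixed points of the convex set $\mathcal U_s$. Divide the segment between them into $\lceil\sqrt n\rceil$ equal parts. On one part, $\Gamma$ changes by at least $cn^{-1/2}$. The Kullback-Leibler divergence between the laws of the data at its endpoints is bounded. The two-point bound [22, Theorem 2.2] gives the term $n^{-1/2}$, which completes the proof for summaries.

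Choose a nonzero $w\in C_c^\infty((0,1)^d)$. The summaries $\int_\Omega w\,e_1\cdot T_0\,dx$ and $\int_\Omega w\lambda_0\,dx$ are nondegenerate. Their errors are bounded by a constant times the $H^{-t}$ errors of the corresponding fields. Thus the three bounds above also hold for $T_0$ and $\lambda_0$.

It remains to prove the bound $n^{-(1+s+t)/(d+2s)}$. We deduce it from the case $t=0$.

For $\tau=1$, [18, Theorem 5] states that, for large $B$ and small $\beta$, the minimax squared $L^2(\mu)$ risks of $T_0$ and $\lambda_0$ are at least $cn^{-2(1+s)/(d+2s)}$. In the class used there, the normalized densities lie in $\mathcal U_s$, and the masses are known and bounded above and below. The bound transfers to unit masses by Section 2.1.

For $\tau=0$, we use the bump construction of [9]. Take $q=1$ and $p=\det(I-\nabla^2U[g,\sigma])$, with $g\ne0$, $\sigma_j\in\{0,1\}$, $\varrho\asymp n^{-1/(d+2s)}$ and $\varepsilon=c_0\varrho^s$. Then $T_0=\mathrm{id}-\nabla U$. Changing one $\sigma_j$ changes $T_0$ on one cell, by $c\varepsilon^2\varrho^{d+2}$ in squared norm, at a divergence of at most $Cn\varepsilon^2\varrho^d\le C$. Assouad's lemma [22, Theorem 2.12] gives the same bound.

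Now suppose that an estimator of $T_0-\mathrm{id}$ or $\lambda_0$ has maximal root mean squared risk $\epsilon_n$ in $H^{-t}$. By Lemma 9, its projection onto $\mathcal B_N$ has $L^2$ risk at most $C(N^t\epsilon_n+N^{-1-s})$. Take $N$ dyadic and comparable to a sufficiently large multiple of $n^{1/(d+2s)}$. The $L^2$ lower bound then forces $\epsilon_n\ge cn^{-(1+s+t)/(d+2s)}$. ∎
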